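\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\RR{\mathbb R}
\newcommand\EE{\mathbb E}
\newcommand\BB{\mathbb B}
\newcommand\vre{\varepsilon}
\newcommand\SL{\operatorname{SL}}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\sq{/\!\!/}
\newcommand\cR{\mathcal R}
\newcommand\cN{\mathcal N}
\newcommand\cY{\mathcal Y}
\newcommand\fa{\mathfrak a}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\title[Growth of return sets and projective factors]{Growth of return sets and projective factors for infinite-measure actions of $\SL_n(\RR)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a structure theorem for arbitrary nonsingular actions of $\SL_n(\RR)$ and of its lattices, in particular for actions preserving an infinite measure. If the return sets grow faster than the volume of norm balls raised to the power $\frac12+\frac1{2n-2}$, then the action has a finite invariant measure or an equivariant map to a Grassmannian. The threshold cannot be lowered below $\frac12$. For actions of $\SL_n(\RR)$ above the threshold we determine the growth exponent exactly. No stationarity, smoothness or transitivity is assumed.
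\end{abstract}

\maketitle

\section{Introduction}

\subsection{Orbit sampling in infinite measure}
Let $G=\SL_n(\RR)$ with $n\ge3$, and let $\Gamma$ be a lattice in $G$. Put $G_t=\{g:\log\|g\|\le t\}$, for the operator norm, and $\Gamma_t=\Gamma\cap G_t$. Then $|\Gamma_t|\asymp e^{n(n-1)t}$. When $\Gamma$ acts ergodically on a space $X$ with an infinite invariant measure, the orbit sums
$$\sum_{\gamma\in\Gamma_t}f(\gamma^{-1}x)$$
are much smaller than $|\Gamma_t|$. Gorodnik and Nevo \cite{GN} showed that on a large class of homogeneous varieties of $G$ these sums obey an ergodic theorem after division by a suitable normalization $V(t)$. The normalization can be nearly as large as $|\Gamma_t|$. For the linear action on $\RR^n$ it is $e^{(n-1)^2t}$.

Their method starts from the homogeneous structure of $X$, and it leaves open what a general infinite-measure action can look like. We prove a converse: once the orbit sums grow slightly faster than $|\Gamma_t|^{1/2}$, the action must map equivariantly to a homogeneous variety.

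\subsection{Statement of the main results}
A \emph{nonsingular space} is a standard Borel space $X$ with a Borel action and a quasi-invariant $\sigma$-finite measure $m$. An \emph{invariant probability} on $X$ always means an absolutely continuous one. We write $\pi_X$ for the unitary Koopman representation on $L^2(X)$, and $\Gr_j$ for the Grassmannian of $j$-planes in $\RR^n$. The \emph{growth exponent} of a $G$-space is
$$\delta(X)=\limsup_{t\to\infty}\frac1t\log\Big\|\int_{G_t}\pi_X(g)\,dg\Big\|.$$
For a $\Gamma$-space we use the sum over $\Gamma_t$ instead. For every $G$-space,
\begin{equation}\label{eq:range}
\tfrac12n(n-1)\le\delta(X)\le n(n-1).
\end{equation}

\begin{thm}\label{th:main1}
Assume that
\begin{itemize}
\item $X$ is an ergodic nonsingular $G$-space,
\item $\delta(X)>n^2/2$.
\end{itemize}
Then there are integers $k\ge3$ and $p,q\ge0$ with $p+k+q=n$ for which the following hold.
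\begin{enumerate}
\item[(i)] {\rm Projective factors.} There are equivariant measurable maps $X\to\Gr_q$ and $X\to\Gr_{n-p}$.
\item[(ii)] {\rm Invariant measure.} If $p=q=0$, then $X$ has an invariant probability.
\item[(iii)] {\rm Value of the exponent.} $\delta(X)=\frac12n(n+k-2)$.
\end{enumerate}
\end{thm}

The underlying estimate holds in every direction of the Weyl chamber $\fa^+=\{v_1\ge\dots\ge v_n,\ \sum v_i=0\}$. Put
$$\rho(v)=\frac12\sum_{i<j}(v_i-v_j),\qquad\Theta(v)=\frac12\sum_{i\le n/2}(v_i-v_{n+1-i}).$$

\begin{thm}\label{th:main2}
Assume that
\begin{itemize}
\item $X$ is an ergodic nonsingular $G$-space with no invariant probability,
\item $X$ has no equivariant measurable map to $\Gr_j$ for any $0<j<n$.
\end{itemize}
Then for all $\chi\in C_c(G)$, $\vre>0$ and $v\in\fa^+$,
$$\|\pi_X(\chi)\pi_X(e^v)\pi_X(\chi)\|\ll_{X,\chi,\vre}e^{-\rho(v)+\Theta(v)+\vre|v|}.$$
\end{thm}

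For comparison, tempered representations decay like $e^{-\rho}$, while property (T) gives only $e^{-\Theta}$ \cite{Oh}. For lattices we obtain the following restriction on normalizations.

\begin{thm}\label{th:main3}
Assume that
\begin{itemize}
\item $\Gamma$ acts ergodically on $(X,m)$ and preserves the infinite measure $m$,
\item for some $f\in L^2(X)$ and all $x$ in a set of positive measure,
$$\limsup_{t\to\infty}e^{-at}\sum_{\gamma\in\Gamma_t}|f(\gamma^{-1}x)|>0.$$
\end{itemize}
Then the following hold.
\begin{enumerate}
\item[(i)] {\rm Projective factor.} If $a>n^2/2$, there is a $\Gamma$-equivariant measurable map $X\to\Gr_j$ for some $0<j<n$.
\item[(ii)] {\rm Linear factor.} If $n\ge4$ and $a>n(n-2)$, there is a $\Gamma$-equivariant measurable map from $X$ to $(\RR^n\setminus0)/\pm1$, or to its dual, which carries $m$ to a locally finite measure.
\end{enumerate}
\end{thm}

Since $(n-1)^2>n(n-2)$, part (ii) covers every action whose normalization is as large as that of the linear action.

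These results have some limits. By \eqref{eq:range} the threshold $n^2/2$ cannot be lowered by more than $n/2$, but we do not determine its best value. We do not prove that a normalization exists. We treat only $\SL_n(\RR)$, and for $n=3$ the results follow from the property (T) bound.

\subsection{Comments on earlier work}
\begin{itemize}
\item The model for Theorem \ref{th:main1} is the theorem of Nevo and Zimmer \cite{NZ}: a stationary measure of a higher-rank simple group is invariant or has a projective factor. There are versions for smooth actions \cite{BRW} and for almost stationary measures \cite{GMSY}. A general infinite-measure action has no stationary probability in its measure class.
\item For general actions without an invariant probability, the bound of \cite{Oh} gives $\delta(X)\le n(n-1)-n/2$. Quint \cite{Q} derived the corresponding growth gap for discrete subgroups.
\item The decay of $L^2(G/H)$ has been studied for connected $H$ by Benoist and Kobayashi \cite{BK}, and for discrete $H$ in \cite{LWW,FO}, among others. Our subject is the general action, where there is neither a subgroup nor a topology to work with.
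\item Fr\k{a}czyk and Lee \cite{FL} brought the high entropy method of Einsiedler and Katok \cite{EK} to infinite volume; see also \cite{EFLO}. There a finite measure invariant under the diagonal group comes from the hypotheses. We construct one from growth alone, on a limit space, and most of the work lies in returning from the limit to $X$.
\end{itemize}
Besides the high entropy method, we use averaging of entropy over scales as in \cite{Fu}, Patterson's construction \cite{Pa}, and recurrence of centralizers as in Margulis' superrigidity theorem \cite{Ma}. Definition \ref{d:index} is a measurable analogue of the local structure theorem for algebraic actions \cite{BLV}.

\subsection{Organization of the paper}
In Section \ref{sec:not} we attach an integer $k(X)$ to every $G$-space, using the ergodic components of unipotent radicals. Sections \ref{sec:lim} and \ref{sec:spec} bound the matrix coefficients of $\pi_X$ in terms of $k(X)$. Sections \ref{sec:aff} and \ref{sec:fac} produce the projective factors when $k(X)\ge3$. Section \ref{sec:proof} deduces the main theorems, and Section \ref{sec:ex} contains examples and an application to random partitions.

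\section{Basic notation}\label{sec:not}

\subsection{Groups and spaces}
Let $A=\exp\fa$ be the group of positive diagonal matrices in $G$, and let $N^\pm$ be the upper and lower unipotent groups. A root is a pair $\alpha=(i,j)$ with $i\ne j$. We write $\alpha(v)=v_i-v_j$, and $U_\alpha$ for the root group. Put $\ell(g)=\log\max(\|g\|,\|g^{-1}\|)$, and fix a probability density $\omega=ce^{-\kappa\ell}$ on $G$. It is symmetric and bi-invariant under $K=\operatorname{SO}(n)$, and $\omega(gh)\le e^{\kappa\ell(g)}\omega(h)$.

Spaces are not assumed ergodic unless we say so. Invariance and equivariance hold almost everywhere for each group element. We identify $L^1(X)$ with the absolutely continuous signed measures, on which $G$ acts continuously.

For a closed subgroup $U$, let $X\sq U$ be the space of ergodic components of $U$. It is a nonsingular space for the normalizer of $U$. Let $\|\tau\|_U$ be the norm of the image of $\tau\in L^1(X)$ in $L^1(X\sq U)$. By the Hahn--Banach theorem, $\|\tau\|_U$ is the distance from $\tau$ to the span of the \emph{coboundaries} $u\tau'-\tau'$, where $u\in U$ and $\tau'\in L^1(X)$.

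We use Moore's theorem and the Mautner phenomenon \cite{Z}. We also use property (T) for $\SL_k(\RR)$, $k\ge3$, and for the pair $(\SL_k(\RR)\ltimes\RR^k,\RR^k)$, $k\ge2$ \cite{BHV}.

\subsection{Orbit measures}
Let $r(g,x)=\frac{d(g^{-1}m)}{dm}(x)$, and let $N$ be a connected unipotent subgroup. For $\sigma=Fm\in L^1(X)$, the \emph{orbit measure} at $x$ is
$$M_x(B)=\int_BF(ux)\,r(u,x)\,du,\qquad B\subset N.$$
It satisfies $M_{hx}(B)=M_x(Bh)/r(h,x)$ for $h\in N$. Let $\cN(B',B)$ be the least number of sets $O$ with $O^{-1}O\subset B$ needed to cover $B'$.

\begin{lem}\label{l:cover}
Let $\sigma$ be a probability and $\tilde\sigma$ a positive measure in $L^1(X)$, with orbit measures $M_x$ and $\tilde M_x$.
\begin{enumerate}
\item[(i)] For a bounded identity neighbourhood $B$ and a bounded set $B'$,
$$\int\frac{\tilde M_x(B')}{M_x(B)}\,d\sigma(x)\le\cN(B',B)\,\|\tilde\sigma\|.$$
In particular, if $x$ has law $\sigma$ and $u$ has law proportional to $M_x|_B$, then the law of $ux$ is at most $\cN(B,B)\,\sigma$.
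\item[(ii)] If $N\cong\RR^k$ has unit ball $\BB$, then
$$\sigma\Big\{x:\ \sup_{r>0}\tilde M_x(r\BB)/M_x(r\BB)>\lambda\Big\}\ll_k\|\tilde\sigma\|/\lambda.$$
\end{enumerate}
\end{lem}

\begin{proof}
After the substitution $y=ux$, the integral in (i) becomes
$$\int\int_{B'^{-1}}\frac{dM_y(h)}{M_y(Bh)}\,d\tilde\sigma(y).$$
If $O^{-1}O\subset B$ and $h\in O^{-1}$, then $O^{-1}\subset Bh$. So each set of the cover contributes at most $1$ to the inner integral. For the second assertion, let $\tilde\sigma$ run over the restrictions of $\sigma$ to measurable sets.

Part (ii) is the usual transference argument (cf.\ \cite{Be}). Let $X'$ be the set where the supremum over $r\le r_0$ exceeds $\lambda$. The Besicovitch covering theorem gives
$$M_x\{u\in T\BB:ux\in X'\}\ll\lambda^{-1}\tilde M_x((T+r_0)\BB).$$
Integrate against $m$, divide by the volume of $T\BB$, and let $T$ and then $r_0$ tend to infinity.
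\end{proof}

\subsection{The Levi index}\label{sec:index}
Let $\RR^n=E\oplus P\oplus R$, with summands of dimensions $p,k,q$. We use the following notation throughout:
\begin{itemize}
\item $Q$ is the stabilizer of the flag $E\subset E+P$, and $U$ is its unipotent radical;
\item $L$ is the stabilizer of the three summands, and $\bar U$ is the radical opposite to $U$;
\item $S=\SL(P)\subset L$.
\end{itemize}

\begin{defi}\label{d:index}{\rm
Let $k\ge3$. A nonsingular $G$-space $X$ is \emph{$(p,k,q)$-finite} if $S$ has an invariant probability on $X\sq U$. The \emph{Levi index} $k(X)$ is the largest $k$ for which this holds for some $p,q$. If there is none, we put $k(X)=2$.}
\end{defi}

Thus $k(X)=n$ exactly when $X$ has an invariant probability. The main results rest on the next two theorems.

\begin{thm}\label{th:A}
For every nonsingular $G$-space $X$, $\vre>0$ and $v\in\fa^+$,
$$\|\pi_X(\omega)\pi_X(e^v)\pi_X(\omega)\|\ll_{X,\vre}e^{-\rho(v)+(k(X)-1)\Theta(v)+\vre|v|}.$$
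\end{thm}

\begin{thm}\label{th:B}
If $X$ is $(p,k,q)$-finite with $k=k(X)$, then an invariant subset of $X$ of positive measure has equivariant maps to $\Gr_q$ and to $\Gr_{n-p}$.
\end{thm}

\section{Limit measures}\label{sec:lim}

\subsection{A compact model}
Let $Z$ be the space of functions $z:G\to(0,\infty)$ with $z(e)=1$ and $|\log z(gh)-\log z(h)|\le\kappa\ell(g)$. It is compact and metrizable, and $G$ acts on it by $(hz)(g)=z(gh)/z(h)$.

Let $\sigma_j\in L^1(X)$ be probabilities, and put $\tilde\sigma_j=\omega*\sigma_j$. The continuous version of the Radon--Nikodym cocycle of $\tilde\sigma_j$ defines an equivariant map
$$\iota_j:X\to Z,\qquad\iota_j(x)(g)=\frac{d(g^{-1}\tilde\sigma_j)}{d\tilde\sigma_j}(x).$$
Its domain is the invariant set where $\tilde\sigma_j$ has positive density, and this set carries $\sigma_j$. A weak limit $\mu$ of the measures $\iota_{j*}\sigma_j$ is called a \emph{limit measure} of $X$. We pass to subsequences without comment. Note that $\iota_{j*}\tilde\sigma_j\to\tilde\mu:=\omega*\mu$, and that $d(g^{-1}\tilde\mu)/d\tilde\mu=z(g)$.

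A symmetry of $\mu$ is only an approximate symmetry on $X$. On the ergodic components of $U$, property (T) makes it exact.

\begin{prop}\label{p:transfer}
Let $\mu$ be a limit measure of $X$, and let $k\ge3$. Suppose that a nonzero positive measure $\mu_1\le\mu$ is invariant under a connected Lie subgroup $H\supset S$. Suppose also that $\mathfrak u+\mathfrak c+\mathfrak h=\mathfrak g$, where $\mathfrak c$ is the Lie algebra of the centralizer of $S$. Then $X$ is $(p,k,q)$-finite.
\end{prop}

\begin{proof}
Take compactly supported probability densities $\chi_1,\chi_2,\chi_3$ on $U$, on the connected centralizer of $S$, and on $H$. The product map of these three groups into $G$ is analytic and is a submersion at the identity. Hence $\chi_1*\chi_2*\chi_3$ is absolutely continuous, and
$$\sigma:=\chi_1*\chi_2*\mu_1=\chi_1*\chi_2*\chi_3*\mu_1$$
belongs to $L^1(Z,\tilde\mu)$. For $s\in S$ we have $s\sigma=\chi_1'*\chi_2*\mu_1$, with another probability density $\chi_1'$ on $U$. As $U$ is amenable, $\|\theta*(\chi_1-\chi_1')\|_1$ can be made arbitrarily small by a choice of probability density $\theta$ on $U$. Convolution with $\theta$ does not change images in $Z\sq U$. Therefore $\|s\sigma-\sigma\|_U=0$.

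For $\varphi\in C(Z)$ put $\varphi^g(z)=\varphi(g^{-1}z)z(g^{-1})$. Then
$$g(\varphi\tilde\mu)=\varphi^g\tilde\mu,\qquad g\big((\varphi\circ\iota_j)\tilde\sigma_j\big)=(\varphi^g\circ\iota_j)\tilde\sigma_j.$$
Choose $\varphi\ge0$ with $\|\varphi\tilde\mu-\sigma\|<\vre$. For each $s$ there are finitely many $\varphi_i\in C(Z)$ and $u_i\in U$ with
$$\int\Big|\varphi^s-\varphi-\sum_i(\varphi_i^{u_i}-\varphi_i)\Big|\,d\tilde\mu<3\vre.$$
The integrand is continuous in $(s,z)$. So the inequality holds with $\iota_{j*}\tilde\sigma_j$ in place of $\tilde\mu$, for large $j$ and on a neighbourhood of $s$. Thus $\tau=(\varphi\circ\iota_j)\tilde\sigma_j$ satisfies $\|s\tau-\tau\|_U<3\vre$ on any given compact subset of $S$ when $j$ is large, and its mass is close to that of $\mu_1$. Taking square roots, we obtain almost invariant vectors for $S$ in $L^2(X\sq U)$. By property (T) there is an invariant unit vector. Its squared modulus is an invariant probability.
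\end{proof}

Let $a_\tau$ be a one-parameter subgroup of the centre of $L$ such that $a_\tau ua_\tau^{-1}\to e$ for $u\in U$ as $\tau\to\infty$.

\begin{lem}\label{l:contract}
Let $\sigma\in L^1(X)$ be a probability whose image in $X\sq U$ is $S$-invariant. For $g\in S\cup\bar U$ and $\varphi\in C(Z)$,
$$\int\varphi\circ\iota\;d(ga_\tau\sigma-a_\tau\sigma)\to0\quad\text{as }\tau\to\infty,$$
uniformly in the equivariant map $\iota$ into $Z$.
\end{lem}

\begin{proof}
For $g\in\bar U$ we have $a_\tau^{-1}ga_\tau\to e$, so the measure tends to $0$ in norm. For $g\in S$ it equals $a_\tau(g\sigma-\sigma)$, and $g\sigma-\sigma$ is a norm limit of sums of coboundaries. For a coboundary the claim follows from $a_\tau ua_\tau^{-1}\to e$ and the uniform continuity of $\varphi$.
\end{proof}

\subsection{The roots of an $A$-invariant limit}
Suppose now that the limit measure $\mu$ is $A$-invariant. Fix a cocompact lattice $\Lambda$ in $G$. Let $Y=Z\times G/\Lambda$, and let $\nu$ be the product of $\mu$ and the Haar probability. Unipotent subgroups act freely on $Y$.

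We use the leafwise measures $\nu_y^\alpha$ on $U_\alpha\cong\RR$; see \cite[Th.~6.3]{EL} and \cite[\S\S3--4]{Li}. They are Radon measures, defined up to scalars, with $e$ in their support. They are $A$-equivariant and have the following properties.
\begin{enumerate}
\item[(L1)] If $y$ and $uy$ lie in a fixed conull set, $u\in U_\alpha$, then $\nu_y^\alpha\propto\nu^\alpha_{uy}\cdot u$.
\item[(L2)] If $Y'$ is conull, then for almost every $y$ we have $uy\in Y'$ for $\nu_y^\alpha$-almost every $u$.
\item[(L3)] A measure is $U_\alpha$-invariant if and only if its leafwise measures are Haar.
\end{enumerate}
Let $\Psi(y)$ be the set of roots $\alpha$ for which $\nu_y^\alpha$ is not a point mass. It is $A$-invariant. For $\alpha\in\Psi(y)$, Poincar\'e recurrence shows that $e$ is not isolated in the support of $\nu_y^\alpha$. Let $N^\pm_\Psi$ be generated by the groups $U_\alpha\subset N^\pm$ with $\alpha\in\Psi$.

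The next proposition is the argument of Einsiedler and Katok \cite{EK}. We include the proof because $Y$ is not homogeneous.

\begin{prop}\label{p:high}
\begin{enumerate}
\item[(i)] Let $\Psi_0$ be a value taken by $\Psi$ with positive probability. If $(i,j),(j,l)\in\Psi_0$ and $i\ne l$, then $\nu|_{\{\Psi=\Psi_0\}}$ is $U_{(i,l)}$-invariant. In particular $(i,l)\in\Psi_0$; we say that $\Psi_0$ is \emph{transitive}.
\item[(ii)] There is a conull set $Y'$ such that $y,uy\in Y'$ and $u\in N^\pm$ imply $u\in N^\pm_{\Psi(y)}$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $b\in A$ centralizing $U_\alpha$. We claim that for $y,y'$ in a conull set,
\begin{equation}\label{eq:hopf}
y'=ugy,\quad u\in U_\alpha,\quad b^igb^{-i}\to e\qquad\Longrightarrow\qquad\nu_y^\alpha\propto\nu_{y'}^\alpha\cdot u.
\end{equation}
Take increasing compact subsets of the conull set in (L1), of measure tending to $1$, on which $y\mapsto\nu_y^\alpha$ is continuous. Almost every $b$-orbit spends more than half of its time in one of them. So along a subsequence $b^iy\to z$ and $b^iy'\to uz$ inside one such set. Since $\nu^\alpha$ is constant on $b$-orbits, (L1) gives \eqref{eq:hopf}.

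Taking $u=e$, we see that on a conull set $\nu^\alpha$ is constant along $U_\beta$-orbits whenever $\beta\ne\pm\alpha$. The same argument with $b$ regular shows that $\Psi$ is constant along $N^\pm$-orbits on a conull set. Let $Y_0$ be a conull set with these properties and (L1).

(i) Let $\alpha=(i,j)$, $\beta=(j,l)$ and $\gamma=(i,l)$. Apply (L2) twice. For almost every $y$ and $\nu_y^\alpha\times\nu_y^\beta$-almost every $(u,w)$, the points $uy$, $wy$, $wuy$ and $uwy$ lie in $Y_0$. The last two have the same $\nu^\gamma$ as $y$, and they differ by $[u,w]\in U_\gamma$. So translation by $[u,w]$ multiplies $\nu_y^\gamma$ by a scalar. If $\alpha,\beta\in\Psi(y)$, these translations include arbitrarily small nontrivial ones. Hence $\nu_y^\gamma\propto e^{c(y)t}dt$. The function $c$ is rescaled by $A$, so it vanishes by recurrence. Now use (L3).

(ii) We treat $N^+$. A generic segment from $-\fa^+$ to $\fa^+$ crosses the kernels of the positive roots one at a time, in an order $\alpha_1,\dots,\alpha_d$. Put $N_i=U_{\alpha_i}\cdots U_{\alpha_d}$. Then $N_i=U_{\alpha_i}\ltimes N_{i+1}$, and the $i$th crossing point gives an element $b$ which centralizes $U_{\alpha_i}$ and contracts $N_{i+1}$.

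Suppose that a conull set $Y_{i+1}\subset Y_0$ works for $N_{i+1}$. Let $Y_i\subset Y_{i+1}$ be a conull set on which \eqref{eq:hopf} holds for $b$ and (L2) holds for $Y_{i+1}$. Let $y$ and $y'=ugy$ lie in $Y_i$, with $u\in U_{\alpha_i}$ and $g\in N_{i+1}$. By \eqref{eq:hopf}, for $\nu_y^{\alpha_i}$-almost every $w$, both $wy$ and $wu^{-1}y'=(wgw^{-1})wy$ lie in $Y_{i+1}$. So $wgw^{-1}\in N^+_{\Psi(y)}$. Either $\alpha_i\in\Psi(y)$, or $w=u=e$. In both cases $ug\in N^+_{\Psi(y)}$. Downward induction on $i$ finishes the proof.
\end{proof}

\begin{lem}\label{l:pairs}
Let $(x_j,u_j)$ be random, with $u_j$ in a fixed compact subset of $N^\pm$, and with joint law absolutely continuous with respect to a product measure. Suppose that $x_j$ has law $\sigma_j$ and that the law of $u_jx_j$ is at most $C\sigma_j$. Put $y_j=(\iota_j(x_j),\xi)$, where $\xi$ is an independent uniform point of $G/\Lambda$. Then every limit law $(y,u)$ of $(y_j,u_j)$ satisfies $u\in N^\pm_{\Psi(y)}$ almost surely.
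\end{lem}

\begin{proof}
The law of $y$ is $\nu$, and that of $uy$ is at most $C\nu$. So both points lie in $Y'$.
\end{proof}

A transitive set $\Psi_0$ divides $\{1,\dots,n\}$ into \emph{blocks}: distinct $i,j$ share a block when $(i,j),(j,i)\in\Psi_0$. Two distinct blocks are \emph{unlinked} if no pair in $\Psi_0$ joins them in either direction. Let $u(I)$ be the total size of the blocks unlinked to $I$.

\begin{prop}\label{p:block}
Suppose that a value $\Psi_0$ of positive probability has a block $I$ with $k:=|I|-u(I)\ge3$. Then $k(X)\ge k$.
\end{prop}

\begin{proof}
The complement of $I$ is the disjoint union of three sets. The set $J_0$ consists of the unlinked indices, $J_1$ of those $j$ with $(j,i)\in\Psi_0$ for all $i\in I$, and $J_2$ of those with $(i,j)\in\Psi_0$ for all $i\in I$. Choose $I'\subset I$ with $|I'|=|J_0|$. Let $P=\RR^{I\setminus I'}$, and let $W$ be its coordinate complement.

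Let $H$ be generated by the groups $U_\alpha$ for which $\alpha\in\Psi_0$ has an index in $I$. Since $|I|\ge3$, Proposition \ref{p:high}(i) shows that $H$ preserves the projection $\mu_1$ of $\nu|_{\{\Psi=\Psi_0\}}$ to $Z$. Its Lie algebra contains $\mathfrak{sl}(P)$, $\Hom(P,W_1)$ and $\Hom(W/W_2,P)$, where $W_1=\RR^{I'\cup J_1}$ and $W_2=\RR^{J_0\cup J_1}$. These two subspaces have equal dimension, so they have a common complement $E$ in $W$. Take $R=W_1$. Then $\mathfrak u$ contains $\Hom(P,E)$ and $\Hom(W/E,P)$. Hence $\mathfrak u+\mathfrak c+\mathfrak h=\mathfrak g$, and Proposition \ref{p:transfer} applies.
\end{proof}

\section{The spectral estimate}\label{sec:spec}

\subsection{An inequality for transitive sets}
The following is an inequality of the kind studied in \cite{BK}.

\begin{lem}\label{l:comb}
Let $k\ge1$, and let $\Psi_0$ be transitive with $|I|-u(I)\le k$ for all blocks $I$. Then for $v\in\fa^+$,
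$$\sum_{\alpha\in\Psi_0}|\alpha(v)|\le2\rho(v)+2(k-1)\Theta(v).$$
\end{lem}

\begin{proof}
Both sides are linear on $\fa^+$. So we may take $v$ to be the indicator of $\{1,\dots,d\}$, up to a constant. Then $2\Theta(v)=\min(d,n-d)$. Let $I$ have $a_I$ elements which are at most $d$, and $b_I$ other elements. The left side minus $2\rho(v)$ equals
\begin{equation}\label{eq:excess}
\sum_Ia_Ib_I-\sum_{\{I,J\}\text{ unlinked}}(a_Ib_J+b_Ia_J).
\end{equation}

Call $I$ \emph{large} if $|I|>u(I)$. Two large blocks are never unlinked. For large $I$, let $a'$ and $b'$ be the sums of $a_J$ and $b_J$ over the blocks $J$ unlinked to $I$. The terms of \eqref{eq:excess} coming from $I$, from these $J$, and from the pairs $\{I,J\}$ add up to at most $(a_I-a')(b_I-b')$. The two factors are integers whose sum lies in $[1,k]$. So the product is at most $(k-1)\min(a_I,b_I)$. The sum over large $I$ is at most $(k-1)\min(d,n-d)$. Here no negative term has been used twice.

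Each remaining block $J$ has $u(J)\ge|J|$, and no pair containing it has been used. For any two blocks,
$$a_Jb_{J'}+b_Ja_{J'}\ge\frac{|J'|}{|J|}a_Jb_J+\frac{|J|}{|J'|}a_{J'}b_{J'},$$
since the difference is $|J||J'|(a_J/|J|-a_{J'}/|J'|)^2$. So the remaining terms have a nonpositive sum.
\end{proof}

\subsection{From matrix coefficients to growth along orbits}
We now prove Theorem \ref{th:A}. Put $k=k(X)$ and $\pi=\pi_X$, and suppose that the estimate fails. Then there are $\vre>0$, $T_j\to\infty$, unit vectors $v_j\to v$ in $\fa^+$, and nonnegative unit vectors $h_j,h_j'\in L^2(X)$ with the following property. Put $f=\pi(\omega)h_j$ and $f'=\pi(e^{T_jv_j})\pi(\omega)h_j'$. Then
$$c_j:=\langle f,f'\rangle\ge\exp\big(T_j(-\rho(v)+(k-1)\Theta(v)+\vre)\big).$$
Write $w_j=T_jv_j$. By the choice of $\omega$,
\begin{equation}\label{eq:harnack}
\pi(g)f\le e^{\kappa\ell(g)}f,\qquad\pi(g)f'\le e^{\kappa\ell(e^{-w_j}ge^{w_j})}f'.
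\end{equation}

Let $x$ be random with density $F=ff'/c_j$, and let $M_x^\pm$ be the orbit measures of $Fm$ on $N^\pm$. For $w\in\fa$ let $B_w^\pm=e^wB_0^\pm e^{-w}$, where $B_0^\pm\subset N^\pm$ consists of the matrices with entries in $[-1,1]$. Define
$$\Delta(w)=\EE\log\frac{M_x^+(B_w^+)\,M_x^-(B_0^-)}{M_x^+(B_0^+)\,M_x^-(B_w^-)}.$$
By Lemma \ref{l:cover}(i) and Jensen's inequality, the expectation exists, and uniformly in $j$ and $w$,
\begin{equation}\label{eq:lip}
|\Delta(w+w')-\Delta(w)|\ll1+|w'|.
\end{equation}

The density of $M_x^\pm$ at $u$ is $c_j^{-1}\,\pi(u^{-1})f(x)\,\pi(u^{-1})f'(x)$. So \eqref{eq:harnack} gives
$$M_x^+(B_0^+)\ll F(x),\qquad M_x^-(B_{w_j}^-)\ll e^{-2\rho(w_j)}F(x).$$
Next apply Lemma \ref{l:cover}(i) with $\tilde\sigma=f'^2m$ and with $\tilde\sigma=f^2m$, and use \eqref{eq:harnack} again. This gives
$$\EE\,\frac{e^{2\rho(w_j)}f'(x)^2}{M_x^+(B_{w_j}^+)}\ll1,\qquad\EE\,\frac{f(x)^2}{M_x^-(B_0^-)}\ll1.$$
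Since $f^2f'^2/F^2=c_j^2$, these four estimates and Jensen's inequality yield
\begin{equation}\label{eq:end}
\Delta(w_j)\ge4\rho(w_j)+2\log c_j-O(1).
\end{equation}

\subsection{Averaging over scales}
Let $w=\tau v_j+w'$, where $\tau$ is uniform in $[0,T_j]$ and $w'$ is uniform in the ball of radius $\sqrt{T_j}$ in $\fa$, with $\tau,w',x$ independent. Let $\sigma_j$ be the law of $e^{-w}x$. These measures are asymptotically $A$-invariant in norm, so their limit measure $\mu$ is $A$-invariant. Let $\nu$ and $\Psi$ be as in Section \ref{sec:lim}.

Fix $t\ge1$. By telescoping in $\tau$ and \eqref{eq:lip},
$$\EE\big(\Delta(w+tv_j)-\Delta(w)\big)=\frac t{T_j}\Delta(w_j)+o(1).$$
Replacing $tv_j$ by $tv$ costs $O(1)$ for large $j$. So \eqref{eq:end} gives
\begin{equation}\label{eq:lower}
\liminf_{j}\EE\log(\varrho^+\varrho^-)\ge2t\big(\rho(v)+(k-1)\Theta(v)+\vre\big)-O(1),
\end{equation}
where
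$$\varrho^+=\frac{M_x^+(B^+_{w+tv})}{M_x^+(B^+_w)}\ge1,\qquad\varrho^-=\frac{M_x^-(B^-_w)}{M_x^-(B^-_{w+tv})}\ge1.$$
Here and below $O(1)$ is independent of $t$. We claim that
\begin{equation}\label{eq:upper}
\limsup_j\EE\log\varrho^\pm\le t\int\sum_{\alpha\in\Psi(y),\ \pm\alpha>0}|\alpha(v)|\,d\nu(y)+O(1).
\end{equation}

Consider the plus sign. Fix an open identity neighbourhood $O\subset N^+$ with $O^{-1}O\subset B_0^+$. Let $\Psi_0$ be transitive. By comparing volumes in $N^+_{\Psi_0}$, we can cover $N_{\Psi_0}^+\cap B_{tv}^+$ by
$$\cN_{\Psi_0}\ll\exp\Big(t\sum_{\alpha\in\Psi_0,\ \alpha>0}\alpha(v)\Big)$$
left translates of $O$. Let $O_{\Psi_0}$ be their union.

Given $(x,w)$, choose $u$ with law proportional to $M_x^+|_{B^+_{w+tv}}$. By Lemma \ref{l:cover}(i), the pair $(x_j,u_j)=(e^{-w}x,e^{-w}ue^w)$ satisfies the hypotheses of Lemma \ref{l:pairs}. Let $\eta>0$. Choose a function $\Psi'$ on $Y$, with transitive values, which is continuous $\nu$-almost everywhere and equals $\Psi$ outside a set of measure less than $\eta$. For large $j$, Lemma \ref{l:pairs} shows that $u_j\in O_{\Psi'(y_j)}$ with probability at least $1-\eta$.

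Hence, outside an event of probability $2\eta$, this has conditional probability at least $\frac12$ given $(x,w,y_j)$. In that case
$$\varrho^+\le2\,\cN_{\Psi'(y_j)}\sum_{\Psi_0}\frac{M_x^+(e^wO_{\Psi_0}e^{-w})}{\cN_{\Psi_0}\,M_x^+(B_w^+)}.$$
By Lemma \ref{l:cover}(i), the sum has expectation $O(1)$, and $\EE\varrho^+\ll_t1$. So the exceptional event contributes $O_t(\sqrt\eta)$ to $\EE\log\varrho^+$, and its complement contributes at most $\EE\log\cN_{\Psi'(y_j)}+O(1)$. Letting $j\to\infty$ and then $\eta\to0$ proves \eqref{eq:upper} for the plus sign. For the minus sign, choose $u$ from $M_x^-|_{B_w^-}$, and cover $N^-_{\Psi_0}\cap B_0^-$ by translates of $e^{tv}Oe^{-tv}$, with $O\subset N^-$. The rest is identical.

Now compare \eqref{eq:lower} with \eqref{eq:upper} and let $t\to\infty$. Some value $\Psi_0$ of positive probability violates the conclusion of Lemma \ref{l:comb}. So it has a block with $|I|-u(I)\ge k+1\ge3$. Proposition \ref{p:block} gives $k(X)\ge k+1$, a contradiction. This proves Theorem \ref{th:A}. \qed

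\section{Actions of the special affine group}\label{sec:aff}

In this section $G=\SL_{k+1}(\RR)$ with $k\ge3$, and $(p,q)=(0,1)$. Thus $S=\SL_k(\RR)$, and $U=\RR^k$ is the last column of $N^+$. We write $U$ additively.

\begin{thm}\label{th:affine}
Assume that
\begin{itemize}
\item the nonsingular $G$-space $X$ has no invariant probability,
\item $\bar\sigma$ is an $S$-invariant probability on $\Omega=X\sq U$.
\end{itemize}
Let $X_0\subset X$ be the preimage of the set where $\bar\sigma$ has positive density. Then there is a map $X_0\to\RR^k$ which is equivariant for the affine action of $S\ltimes U$.
\end{thm}

Fix a probability $\sigma$ equivalent to $m|_{X_0}$ with image $\bar\sigma$, and let $M_x$ be its orbit measures on $U$.

\subsection{The translations are dissipative}

\begin{prop}\label{p:diss}
$M_x(U)<\infty$ for almost every $x\in X_0$.
\end{prop}

\begin{proof}
For $\tau\ge0$ let $X^\tau$ be the set where $\int(1+|u|)^{-\tau}dM_x=\infty$. It is $U$-invariant. The orbit measure of $s\sigma$ at $sx$ is proportional to $s_*M_x$, and $s\sigma$ is equivalent to $\sigma$. So Lemma \ref{l:cover}(ii) shows that $X^\tau$ is also $S$-invariant. Suppose that $X^0$ is not null. After restricting $\sigma$ to an invariant set, we are in one of two cases.
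\begin{enumerate}
\item[(a)] Almost every $x$ lies in $X^0$ and in no $X^\tau$ with $\tau>0$. We put $W_i(u)=(1+|u|)^{-1/i}$.
\item[(b)] Almost every $x$ lies in $X^\tau$, for a fixed $\tau\in(0,1)$. We put $W_i(u)=(1+|u|)^{-\tau}(1+|u|/i)^{-k-1}$.
\end{enumerate}
Here $i\to\infty$ through real values. In both cases $\int W_i\,dM_x$ is finite and tends to infinity. Let $\lambda_{i,x}$ be the probability proportional to $W_iM_x$, and let $\EE$ denote integration against $\sigma$.

\smallskip
\emph{Asymptotic invariance.} Call a family $w_i$ admissible if $|w_i|\ll W_i$ and, for each $u_0$,
$$\sup_i|w_i(u+u_0)-w_i(u)|/W_i(u)\to0\quad\text{as }|u|\to\infty.$$
Let $w_i$ and $w_i'$ be admissible with $w_i'\gg W_i$. Let $\Phi$ be continuous on a compact interval containing the values of all $w_i/w_i'$. We claim that for $s\in S$,
\begin{equation}\label{eq:asinv}
\EE\,\Phi\Big(\frac{\int w_i(su)\,dM_x}{\int w_i'(su)\,dM_x}\Big)-\EE\,\Phi\Big(\frac{\int w_i\,dM_x}{\int w_i'\,dM_x}\Big)\to0.
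\end{equation}
Let $\varrho_i(x)$ be the second ratio, and let $\varrho_i'(x)$ be the same ratio formed with the orbit measures of $s\sigma$. Then \eqref{eq:asinv} says that $\int\Phi(\varrho_i')\,d(s\sigma)-\int\Phi(\varrho_i)\,d\sigma\to0$.

The measure $s\sigma-\sigma$ is a norm limit of sums of coboundaries $u_0\theta-\theta$ with $|\theta|\le C\sigma$. If $M_x^\theta$ is the orbit measure of $\theta$, then that of the coboundary integrates $w_i$ to
$$\int\big(w_i(u+u_0)-w_i(u)\big)\,dM_x^\theta=o\Big(\int W_i\,dM_x\Big).$$
The error of approximation is controlled by Lemma \ref{l:cover}(ii), because $W_i$ is radially decreasing. Hence $\varrho_i'-\varrho_i\to0$ in measure. Admissibility also gives $\varrho_i(u_0x)-\varrho_i(x)\to0$, and so $\int\Phi(\varrho_i)\,d(s\sigma-\sigma)\to0$. This proves \eqref{eq:asinv}.

\smallskip
\emph{Case (a).} Take $w_i'=W_i$ and $w_i(u)=W_i(u)\varphi(\RR u)$, with $\varphi$ continuous on $\mathbb P^{k-1}$, and let $\Phi$ be the identity. Here $W_i(su)/W_i(u)\to1$ uniformly. So \eqref{eq:asinv} shows that every limit of the images of $\EE\lambda_{i,x}$ in $\mathbb P^{k-1}$ is $S$-invariant. No such probability exists.

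\smallskip
\emph{Case (b).} Put
$$c_i(s)=\EE\log\int\frac{W_i(su)}{W_i(u)}\,d\lambda_{i,x}(u).$$
These functions are locally bounded, uniformly in $i$. Take $w_i=W_i\circ s'$, $w_i'=W_i$ and $\Phi=\log$ in \eqref{eq:asinv}. We get $c_i(s's)-c_i(s)-c_i(s')\to0$. Since $S$ is perfect, $c_i\to0$ pointwise.

Let $\beta$ be the uniform measure on a nontrivial double coset of $\operatorname{SO}(k)$ in $S$. The function $\tau\mapsto\int(|su|/|u|)^{-\tau}d\beta(s)$ does not depend on $u$, is strictly convex, and equals $1$ at $0$ and at $k$. So there are $\vartheta<1$, $C$ and $\eta>0$ such that $\int W_i(su)\,d\beta(s)$ is at most $\vartheta W_i(u)$ for $C\le|u|\le\eta i$, and at most $CW_i(u)$ everywhere. Also $\lambda_{i,x}(C\BB)\to0$. Jensen's inequality gives
$$o(1)=\int c_i\,d\beta\le\log\big(\vartheta+C\,\EE\lambda_{i,x}\{|u|>\eta i\}+o(1)\big).$$
Thus, with $r=\eta i$, the quantity $\EE\lambda_{i,x}\{|u|>r\}$ is bounded below for large $r$.

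For $|u|\ge r$ we have $W_i(u)\ll(r/|u|)^{k+1}\min_{r\BB}W_i$. Lemma \ref{l:cover}(i), applied to dyadic shells, then gives $\EE\lambda_{i,x}\{|u|>Dr\}\ll1/D$. Since $W_i$ is radially decreasing, we conclude that for some $D$ and $c>0$,
\begin{equation}\label{eq:shell}
\EE\,\frac{M_x(Dr\BB\setminus r\BB)}{M_x(Dr\BB)}\ge c\qquad\text{for all large }r.
\end{equation}

Normalize $a_t$ so that it contracts $U$ by $e^{-t}$. Let $t$ be uniform in $[0,j]$, let $x$ have law $\sigma$, and let $u$ have law proportional to $M_x|_{De^t\BB}$. Let $\sigma_j$ be the law of $a_tx$. The limit measure is invariant under the group $(a_t)$, and under $S$ and $\bar U$ by Lemma \ref{l:contract}. So it is $A$-invariant, and $\Psi$ contains all roots of $S$ and $\bar U$.

Apply Lemma \ref{l:pairs} to the pairs $(a_tx,e^{-t}u)$. By \eqref{eq:shell}, with positive probability $\Psi$ also contains a root of $U$. By transitivity it then contains all roots. Proposition \ref{p:block} now gives an invariant probability on $X$, a contradiction.
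\end{proof}

\subsection{Removing the cocycle}
\begin{proof}[Proof of Theorem \ref{th:affine}]
For $\xi\in U^*$ let $\mathcal A_\xi$ be the set of measurable functions $\phi:X_0\to\RR$ with $\phi(ux)=\phi(x)+\xi(u)$. It is nonempty: by Proposition \ref{p:diss} we may take $-\phi(x)$ to be the least median of $\xi$ under $M_x$. The group $S$ acts on functions, and $s\mathcal A_\xi=\mathcal A_{s\xi}$. We must find a linear equivariant choice $\xi\mapsto\phi_\xi\in\mathcal A_\xi$.

Let $\xi\ne0$. Its stabilizer is $S_\xi\cong\SL_{k-1}(\RR)\ltimes N_\xi$, with $N_\xi\cong\RR^{k-1}$. For $\phi\in\mathcal A_\xi$, the differences $\phi(sx)-\phi(x)$ form a real cocycle of $S_\xi$ over $(\Omega,\bar\sigma)$. In the skew product on $\Omega\times\RR$, the normalized indicators of $\Omega\times[-T,T]$ are almost invariant. By relative property (T) and exhaustion, there is an $N_\xi$-invariant integrable function on $\Omega\times\RR$ which is nonnegative and is nonzero on almost every fibre. Subtracting its fibrewise median from $\phi$, we get an $N_\xi$-fixed element of $\mathcal A_\xi$.

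By Moore's theorem, the $N_\xi$-fixed elements of $\mathcal A_\xi$ form a coset of the space $\mathcal I$ of $S$-invariant functions on $\Omega$. The perfect group $S_\xi$ acts on this coset by translations, hence trivially. Take $d\in S$ with $d\xi=2\xi$. For $\phi$ in the coset we have $d\phi-2\phi\in\mathcal I$. So exactly one element $\phi_\xi$ of the coset satisfies $d\phi_\xi=2\phi_\xi$, and it does not depend on $d$. Uniqueness gives $s\phi_\xi=\phi_{s\xi}$ and $\phi_{c\xi}=c\phi_\xi$.

Finally, let $\xi$ and $\xi'$ be independent. As $k\ge3$, some $d\in S$ doubles both. Then $\psi=\phi_{\xi+\xi'}-\phi_\xi-\phi_{\xi'}$ is a function on $\Omega$ with $d\psi=2\psi$. Since $d$ preserves $\bar\sigma$, we get $\psi=0$.
\end{proof}

\section{Construction of the projective factors}\label{sec:fac}

We now prove Theorem \ref{th:B}. Let $X$ be $(p,k,q)$-finite with $k=k(X)$. Choose an $S$-invariant probability $\bar\sigma$ on $\Omega=X\sq U$ whose density is positive on a maximal set. The preimage $X_0$ of this set is $Q$-invariant, because $SU$ is normal in $Q$. Twisting the action by the transpose-inverse automorphism exchanges $p$ and $q$. We refer to this as \emph{duality}.

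\subsection{A canonical splitting}
Let $U_0=\Hom(R,E)\subset U$. Then
$$\mathfrak v:=U/U_0=\Hom(R,P)\oplus\Hom(P,E),$$
and $Q$ acts affinely on $\mathfrak v\cong Q/LU_0$.

\begin{lem}\label{l:split}
There is a $Q$-equivariant map $\zeta:X_0\to\mathfrak v$.
\end{lem}

\begin{proof}
Let $b$ be a member of a basis of $R$. Let $U^b$ be the unipotent radical of the stabilizer of $E\subset E+P+\RR b$, and put $V^b=\Hom(\RR b,P)$. The group $\SL(P\oplus\RR b)$ acts on $X\sq U^b$, and it has no invariant probability there, by the maximality of $k$. Since $U\subset V^bU^b$, the space $(X\sq U^b)\sq V^b$ is a factor of $\Omega$. So it carries an $S$-invariant probability, the image of $\bar\sigma$.

Theorem \ref{th:affine} gives a map $X_0\to V^b$ which is $U^b$-invariant and $SV^b$-equivariant. Letting $b$ vary, we get an $SU$-equivariant map to $\Hom(R,P)$. Duality gives one to $\Hom(P,E)$, and together they define $\zeta$.

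Two $SU$-equivariant maps $X_0\to\mathfrak v$ differ by an $S$-equivariant map $\Omega\to\mathfrak v$. That map vanishes, since the only $S$-invariant probability on $\mathfrak v$ is the point mass at $0$. So $\zeta$ is unique, and therefore $Q$-equivariant.
\end{proof}

Put $\cR(x)=\zeta(x)(E+R)$ for $x\in X_0$, and $\cR(x)=*$ otherwise. For a flag $y=(gE,g(E+P))$ put $\cR(x;y)=g\cR(g^{-1}x)$. For each $y$ this is a well-defined measurable function of $x$, and it depends continuously on $y$ in measure. It satisfies $\cR(hx;hy)=h\cR(x;y)$ for $h\in G$. If $y=(E',E'')$ and $\cR(x;y)\ne*$, then
\begin{equation}\label{eq:transv}
\dim\cR(x;y)=p+q,\qquad\cR(x;y)\cap E''=E'.
\end{equation}

\subsection{The recurrence argument}
Write $P=P_1\oplus\RR e$. We shall use the following construction twice. Let $\cY$ be a projective space on which $U/U_0$ acts, with its smooth measure class. Let $\phi(x;y)$, $y\in\cY$, be an equivariant family of subspaces containing $E$ (or $*$). Put
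$$\hat\phi(x;y)=\zeta(x)^{-1}\phi(x;\zeta(x)y),\qquad x\in X_0.$$
This is defined for almost every $(x,y)$. It is $U$-invariant in $x$, so it is a function on $\Omega\times\cY$. It is also equivariant under the elements of $S$ preserving $\cY$.

Suppose that $S_1\subset S$ is generated by unipotent elements and fixes $\cY$ pointwise. For almost every $y$, the map $\hat\phi(\cdot\,;y)$ carries $\bar\sigma$ to an $S_1$-invariant probability. A recurrent point of a unipotent transformation of a Grassmannian is fixed. Hence
\begin{equation}\label{eq:fixed}
\hat\phi(x;y)\text{ is }S_1\text{-invariant for almost every }(x,y).
\end{equation}

\begin{lem}\label{l:up}
$\cR(x;E',E'')$ does not depend on $E''$, and $X_0$ is $G$-invariant.
\end{lem}

\begin{proof}
The first assertion is empty if $q=0$, so let $q\ge1$. Let $\cY$ consist of the flags $(E,E'')$ with $E''\supset E+P_1$, and let $\phi=\cR$. The flags with $E''=E+P_1+\RR(e+b)$, $b\in R$, form an affine chart centred at $y_0=(E,E+P)$.

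We first show that $\hat\phi\ne*$ almost everywhere. Let $\sigma\in L^1(X)$ be a probability with image $\bar\sigma$, and put $\psi(y)=\sigma\{x:\hat\phi(x;y)=*\}$. By continuity, $\sigma\{x:\cR(x;y)=*\}\to0$ as $y\to y_0$. The elements of a compact subset of $U$ fix $y_0$ and have bounded distortion near it. So the averages of $\psi$ over small balls about $y_0$ tend to $0$. Now take $d\in S$ with $dP_1=P_1$ and $de=2e$. It preserves $\bar\sigma$, hence $\psi$, and it acts on the chart by $b\mapsto b/2$. Therefore $\psi=0$ almost everywhere.

Next let $S_1\cong\SL(P_1)\ltimes P_1$ consist of those $s\in S$ with $(s-1)P\subset P_1$. It fixes $\cY$ pointwise. By \eqref{eq:transv} and \eqref{eq:fixed}, $\hat\phi/E$ is an $S_1$-invariant $q$-plane in $P\oplus R$ which meets $P_1$ trivially. So $S_1$ fixes it pointwise, and it equals $R$. This means that $\cR(x;y)=\cR(x;y_0)$ on $X_0$ for almost every $y\in\cY$, and then for every $y\in\cY$ by continuity.

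Let two flags have the same $E'$, and let their larger members meet in codimension one. By equivariance, and by exchanging the roles of the two flags, they give the same function of $x$. Any two choices of $E''$ are joined by a chain of such steps. This proves the first assertion.

In particular, $X_0$ is invariant under the stabilizer of $E$. By duality it is invariant under the stabilizer of $E+P$. These two groups generate $G$.
\end{proof}

From now on $X=X_0$, and we write $\cR_p(x;E')=\cR(x;E',E'')$.

\begin{lem}\label{l:down}
Let $F\in\Gr_{p+1}$. The subspace $\cR_{p+1}(x;F):=\cR_p(x;E')+F$ has dimension $p+1+q$ and does not depend on the hyperplane $E'\subset F$.
\end{lem}

\begin{proof}
We may take $F=E+\RR e$. Let $\cY$ be the set of hyperplanes of $F$, let $\phi(x;E')=\cR_p(x;E')+F$, and let $S_1=\SL(P_1)$. Apply \eqref{eq:transv} to the flags $(E',E+P)$. It shows that $\hat\phi/F$ is a complement to $P_1$ in $\RR^n/F=P_1\oplus R$. By \eqref{eq:fixed} this complement is $S_1$-invariant. Since $\dim P_1\ge2$, it equals $R$. So $\phi(x;E')=\zeta(x)(F+R)$ for almost every $E'$, and for every $E'$ by continuity.
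\end{proof}

\subsection{Descent}
We construct, for $j=p-1,\dots,0$, an equivariant family $\cR_j(x;F)\in\Gr_{j+q}$ indexed by $F\in\Gr_j$, such that
\begin{equation}\label{eq:descent}
F\subset\cR_j(x;F),\qquad\cR_{j+1}(x;F')=\cR_j(x;F)+F'\quad\text{for }F\subset F'\in\Gr_{j+1}.
\end{equation}
For $j=p$ this is Lemma \ref{l:down}. Suppose that it holds for $j+1$, and fix $F\in\Gr_j$.

Let $l_1,l_2,l_3$ be lines which are independent modulo $F$, and put $A_i=\cR_{j+1}(x;F+l_i)$. Then
$$A_1+l_2=A_2+l_1=\cR_{j+2}(x;F+l_1+l_2).$$
So $A_1$ and $A_2$ are distinct and meet in codimension one. The same holds for the other two pairs. Three such subspaces either have a common hyperplane or all lie in $A_1+A_2$.

In the second case $l_3\subset\cR_{j+2}(x;F+l_1+l_2)$. This subspace is proper, since $j+2+q<n$. By Fubini's theorem the event is null for almost every $l_3$. By equivariance under the stabilizer of $F+l_1+l_2$, it is null for every $l_3$.

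Hence $A_1\cap A_2=A_1\cap A_3=A_2\cap A_3$. Changing one line at a time, we see that $\cR_j(x;F):=A_1\cap A_2$ does not depend on the lines. So it is equivariant. It satisfies \eqref{eq:descent} because $l_1\not\subset A_2$.

The map $x\mapsto\cR_0(x;0)$ is the required map to $\Gr_q$. Duality gives the map to $\Gr_{n-p}$. This proves Theorem \ref{th:B}. \qed

\section{Completion of the proof of the main theorems}\label{sec:proof}

\subsection{The growth exponent}

\begin{prop}\label{p:exp}
For every nonsingular $G$-space,
$$\tfrac12n(n-1)\le\delta(X)\le\tfrac12n(n+k(X)-2),$$
with equality on the right when $k(X)\ge3$.
\end{prop}

\begin{proof}
Put $k=k(X)$. We have $1_{G_t}\ll\omega*1_{G_{t+1}}*\omega$, and the Haar density in Cartan coordinates is $O(e^{2\rho})$. By positivity and Theorem \ref{th:A}, $\delta(X)$ is at most the maximum of $\rho+(k-1)\Theta$ on $\{v\in\fa^+:v_1\le1\}$. A nonzero vertex of this simplex has $d$ entries equal to $1$, where $1\le d<n$, and its other entries are equal. There $\rho=nd/2$ and $\Theta\le n/2$. This gives the upper bound.

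Now let $X$ be $(p,k,q)$-finite, with the coordinate decomposition, and let $\sigma$ be as in Lemma \ref{l:contract}. Let $L_1$ be the connected lower triangular subgroup of the centralizer of $S$ in $L$. Take asymptotically invariant probability densities $\theta_j$ on the amenable group $L_1$. Lemma \ref{l:contract} applies to each $\theta_j*\sigma$. So if $\tau_j\to\infty$ fast enough, the limit measure $\mu$ of $\sigma_j=a_{\tau_j}\theta_j*\sigma$ is invariant under $Q'=SL_1\bar U$. This group is the identity component of a parabolic subgroup.

The equivariant Markov kernel $gQ'\mapsto g\mu$ carries the $K$-invariant probability on $G/Q'$ to $\tilde\mu$. Markov kernels do not decrease the Hellinger affinity. Therefore the unit vectors $f_j=(d\tilde\sigma_j/dm)^{1/2}$ satisfy
$$\lim_j\langle\pi_X(g)f_j,f_j\rangle=\int z(g^{-1})^{1/2}\,d\tilde\mu(z)\ge\langle\pi_{G/Q'}(g)1,1\rangle.$$
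The right side is the spherical function $\varphi_\lambda(g)$, where $\lambda$ is the decreasing rearrangement of $(\frac{k-1}2,\frac{k-3}2,\dots,-\frac{k-1}2,0,\dots,0)$. Restricting Harish-Chandra's integral to a neighbourhood of the identity in $K$ gives $\varphi_\lambda(e^v)\gg e^{(\lambda-\rho)(v)}$ on $\fa^+$. Integrate over those $g\in G_t$ whose Cartan projection is within a bounded distance of $t(1,\dots,1,1-n)$. We get
$$\delta(X)\ge\tfrac12n(n-1)+\tfrac12n(k-1).$$
With $k=1$, so that $S$ is trivial, the same argument applies to every $X$.
\end{proof}

\subsection{Proof of Theorems \ref{th:main1} and \ref{th:main2}}
If $\delta(X)>n^2/2$, then $k(X)\ge3$ by Proposition \ref{p:exp}. That proposition and Theorem \ref{th:B} give Theorem \ref{th:main1}. Under the hypotheses of Theorem \ref{th:main2}, Theorem \ref{th:B} forces $k(X)=2$. The estimate then follows from Theorem \ref{th:A}, since $|\chi|\ll\omega$. \qed

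\subsection{Proof of Theorem \ref{th:main3}}\label{sec:lattice}
For $a'>\delta(X)$, the series $\sum_{t\in\mathbb N}e^{-a't}\sum_{\gamma\in\Gamma_t}\pi_X(\gamma)|f|$ converges in $L^2$, hence almost everywhere. So $\delta(X)\ge a$.

Let $\hat X=(G\times X)/\Gamma$ be the induced $G$-space, with its invariant measure $\hat m$. Test its operators on functions $1_O\otimes h$, where $h\ge0$ and $O$ is a small identity neighbourhood. Since $O\Gamma_tO^{-1}\subset G_{t+1}$, we get $\delta(\hat X)\ge\delta(X)$. Invariant probabilities on $\hat X$ correspond to those on $X$. Likewise $G$-maps from $\hat X$ to a $G$-space correspond to $\Gamma$-maps from $X$ to it. So (i) follows from Theorem \ref{th:main1}.

In (ii) we have $k(\hat X)=n-1$, and by duality we may assume that $(p,q)=(0,1)$. Let $X_1$ be the fibre of $\hat X\to\Gr_1$ over the line $R$. It is an ergodic space for the stabilizer $L\bar U$ of $R$. The group $U$ acts simply transitively on a conull subset of $\Gr_1$, so $X_1\cong\hat X\sq U$ as an $L$-space. By Lemma \ref{l:up}, $S$ preserves a probability in the measure class of $X_1$. By the Mautner phenomenon, so does $H=S\bar U$.

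The measure $\hat m$ corresponds to an $H$-invariant measure on $X_1$ which is scaled by a nontrivial positive character of $L\bar U/H\cong\RR^\times$. Its image on $X_1\sq H$ is $\sigma$-finite, because $H$ also preserves an equivalent probability. A flow which scales a $\sigma$-finite measure exponentially is dissipative: in one direction of time, almost every orbit spends finite time in each set of finite measure. So the ergodic action of $\RR^\times$ on $X_1\sq H$ is transitive, with stabilizer in $\{\pm1\}$.

We obtain a $G$-map $\hat X\to(\RR^n\setminus0)/\pm1$ under which $\hat m$ has $\sigma$-finite image. This image is invariant, so it is a multiple of Lebesgue measure. It equals $\int_{G/\Gamma}gm'\,dg$, where $m'$ is the image of $m$ under the corresponding $\Gamma$-map. Hence $m'$ is locally finite. \qed

\section{Examples and applications}\label{sec:ex}

\subsection{Homogeneous varieties}
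On the space of $j$-frames in $\RR^n$, $j\le n-3$, take $(p,k,q)=(0,n-j,j)$. The generic $U$-orbits are labelled by frames in $\RR^n/P$, and $S$ acts trivially on these. So this space is $(0,n-j,j)$-finite, and its map to $\Gr_j$ is the span of the frame.

Every exponent in Theorem \ref{th:main1}(iii) occurs, on the space $G/Q'$ from the proof of Proposition \ref{p:exp}. The varieties $G/\operatorname{SO}(j,n-j)$ of quadratic forms have neither an invariant probability nor an equivariant map to a Grassmannian. By \eqref{eq:range}, they show that no threshold below $\frac12n(n-1)$ is possible.

\subsection{Invariant random partitions}
Consider a random partition of $\Gamma$ whose law is invariant under left translations. Examples are the clusters of an invariant percolation, and the partition of an orbit by a subrelation of the orbit relation of a free probability-preserving action. Let $X$ be the space of pairs consisting of a partition and one of its classes, with counting measure on the fibres. This is a measure-preserving $\Gamma$-space, usually infinite and not transitive. The spectral radius of such spaces is studied in \cite{AFH}.

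\begin{cor}
Let $[e]$ be the class of the identity, and suppose that
$$\limsup_{t\to\infty}\frac1t\log\EE\,\big|[e]\cap\Gamma_t\big|>\frac{n^2}2.$$
Then, with positive probability, one can equivariantly select either a finite nonempty set of classes, or a nonempty set of classes together with a nonzero proper subspace of $\RR^n$ for each of them.
\end{cor}

\begin{proof}
Let $f$ be the indicator of the pairs whose class contains $e$. It is a unit vector, and $\langle\pi_X(\gamma)f,f\rangle$ is the probability that $\gamma\in[e]$. So $\delta(X)>n^2/2$. Induce to $G$ as in \S\ref{sec:lattice}, and apply Proposition \ref{p:exp} and Theorem \ref{th:B}, neither of which needs ergodicity. Either an invariant subset of $X$ of positive measure maps equivariantly to some $\Gr_j$ with $0<j<n$, or $X$ has an invariant probability. In the second case, a superlevel set of its density is an invariant set of finite positive measure. Such a set has finite fibres almost surely.
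\end{proof}

\end{document}
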